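\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=3cm]{geometry}

\title{The Hirzebruch Genus of a Fano Smoothing from its Mirror}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\hX}{\widehat{X}}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Hom}{Hom}
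\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\begin{abstract}
Let $f$ be a Laurent polynomial in any number of variables, with non-negative coefficients and Fano Newton polytope $P$. The mutations of $f$ deform the toric variety $X_P$. We prove that, whenever the generic fiber is smooth, its Hirzebruch genus, and in particular its Euler number, is given by a motivic integral of $f$. Nothing further is assumed about the singularities of $X_P$ or of $f$. We deduce the Katzarkov--Kontsevich--Pantev mirror conjecture for these pairs at the level of the Hirzebruch genus. The formula applies to every Fano manifold with a terminal toric degeneration.
\end{abstract}

\maketitle

\section{Introduction}

Mirror Symmetry is expected to match Fano varieties with Laurent polynomials. In the conjectural picture of~\cite{CKPT}, the variety $X$ attached to $f$ is a deformation of the toric variety $X_P$ given by the spanning fan of the Newton polytope $P$, in directions prescribed by the mutations of $f$. To use this for classification, one needs to read the topology of $X$ from $f$.

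Coates--Corti--da Silva~\cite{CCdS} study this question for the threefolds constructed by Corti--Hacking--Petracci~\cite{CHP}, where the smoothing has explicit local models. Katzarkov--Kontsevich--Pantev~\cite{KKP} predict the Hodge numbers of $X$ in terms of a compactification of $f$. Their prediction has been verified for del Pezzo surfaces~\cite{LP}, for Fano threefolds~\cite{CP}, and for toric complete intersections~\cite{HL}. These proofs rest on a classification or on equations for $X$. Here we prove a formula that needs neither, and holds in every dimension~$n$.

Let $V(r)$ be the motivic volume of the set of formal loops $x(w)$ in $(\CC^\times)^n$ along which $f$ has a pole of order at most $r$. We measure volume with the Hodge--Deligne polynomial in variables $u,v$, and set $q=uv$. Our formula is
\begin{equation}\label{eq:main}
qV(r-1)-V(r)\;\sim\;(q-1)\sum_{p=0}^n(-1)^{n-p}\,q^p\,\chi\bigl(X,\Omega^p_X(-rK_X)\bigr),
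\end{equation}
where $\sim$ means that the coefficients of any given monomial $u^iv^j$ agree for $r\gg0$. Extrapolating to $r=0$ gives every $\chi(X,\Omega_X^p)$, that is, the Hirzebruch genus. This yields the Euler number and the signature of $X$, and all of its Betti numbers when the Hodge diamond is diagonal.

Any $f$ determines a flat deformation of $X_P$, with one parameter for each mutation (Theorem~\ref{thm:family}). Our main result, Theorem~\ref{thm:main}, is that \eqref{eq:main} holds whenever $f$ has non-negative coefficients and the generic fiber $X$ is a manifold or an orbifold. It implies the Katzarkov--Kontsevich--Pantev conjecture for the Hirzebruch genus, and the topological mirror test for anticanonical Calabi--Yau hypersurfaces (Corollary~\ref{cor:KKP}). When $X_P$ is terminal the family is versal. So \eqref{eq:main} holds for every Fano manifold with a terminal toric degeneration, and in particular for all the mirror pairs proposed by Batyrev~\cite{Bat} (Corollary~\ref{cor:terminal}).

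Two things are not proved here. We obtain alternating sums of Hodge numbers, and not in general the individual numbers. Also, for non-terminal $X_P$ we do not show that every smoothing, or even every smoothing from~\cite{CHP}, lies in one of our families.

The idea is to avoid vanishing cycles on $X_P$ altogether. From chains on the loop space of the mirror torus we build a Gerstenhaber algebra, whose degree-zero part is the anticanonical ring of $X$. The bracket forces this algebra to be locally free over the punctured cone on $X$, and it must then be the algebra of polyvector fields. Hodge theory turns this into \eqref{eq:main}.

Several ingredients have precedents. The deformation given by one mutation is due to Altmann and Ilten~\cite{Alt,Ilt}. Filip~\cite{Fil} combines all mutations for affine threefolds, and our ring is a relative of the mirror algebras of~\cite{GS,KY}. Our operations are modelled on factorization~\cite{BD} and on Borisov's vertex algebras~\cite{Bor}. The algebra imitates symplectic cohomology: see~\cite{BFLN,Bud} for links with arcs and loops, and~\cite{Pom} for the principle that smoothness of the mirror makes a comparison automatic. Formula \eqref{eq:main} is a non-archimedean analogue of the Gamma conjecture as in~\cite{AGIS}, and is reminiscent of the Casselman--Shalika formula~\cite{CS}.

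We relate $V(r)$ to cohomology in \S\ref{sec:loops}, construct the algebra and the deformation in \S\ref{sec:family}, and work out examples in \S\ref{sec:examples}. The formula is proved in \S\ref{sec:main}, and its consequences are drawn in \S\ref{sec:consequences}.

\section{Cohomology and Formal Loops}\label{sec:loops}

Let $N\cong\ZZ^n$ and $M$ be dual lattices, and let $T=\Spec\CC[N]$. Fix $f=\sum_\nu c_\nu x^\nu\in\CC[N]$ whose Newton polytope $P$ is Fano: the origin is an interior point and the vertices are primitive. Put
\[
d=n+1,\qquad \hM=M\oplus\ZZ,\qquad \hT=T\times\CC^\times_y,\qquad W=yf .
\]
For $a=(m,r)\in\hM$ write $\deg a=r$ and $\langle a,\nu\rangle=\langle m,\nu\rangle+r$. Let $\kappa(a)$ be the maximum of $0$ and the numbers $-\langle a,\nu\rangle$, $\nu\in P$. We regard $M$ as the degree-zero part of $\hM$. The monoid $S=\{a:\kappa(a)=0\}$ satisfies $\CC[S]=\bigoplus_rH^0(X_P,-rK_{X_P})$.

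\subsection{Motivic volume}

Let $E(\cdot)\in\ZZ[u,v]$ be the Hodge--Deligne polynomial. If $\Sigma\subset T(\CC[w]/w^K)$ is constructible, we give its preimage in $T(\CC[[w]])$ the volume $E(\Sigma)q^{-n(K-1)}$. Define
\[
V(r)=\sum_{m\in M}\operatorname{vol}\bigl\{x\in T(\CC[[w]]):\ord f(w^mx)\ge-r\bigr\}.
\]
By the next lemma, each monomial $u^iv^j$ occurs in only finitely many terms.

\begin{lemma}\label{lem:codim}
There is a $\delta>0$ such that, for all $m\in M$ and $j\geq0$, the locus where $\ord f(w^mx)\ge j-\kappa(m)$ has codimension at least $j/\delta$.
\end{lemma}

\begin{proof}
Choose coordinates in which the monomials of $f$ have distinct degrees in $x_1$, and let $\delta$ be the spread of these degrees. Fix $x_2,\dots,x_n\in\CC[[w]]^\times$. Up to a power of $x_1$, the function $w^{\kappa(m)}f(w^mx)$ is a polynomial in $x_1$ over $\CC[[w]]$, of degree at most $\delta$ and non-zero modulo $w$. Its order is $\sum\ord(x_1-\rho)$, summed over its integral Puiseux roots $\rho$. If this is at least $j$, then $x_1$ agrees with some root to order $j/\delta$.
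\end{proof}

\subsection{Chains}

A \emph{chain} will mean a semialgebraic Borel--Moore chain with rational coefficients (cf.~\cite[\S9.2]{KS}). This is a finite combination of oriented semialgebraic manifolds, taken up to subdivision and up to subsets of smaller dimension. We use the following standard facts.
\begin{itemize}
\item Products of chains satisfy the Leibniz rule, and pull-back along a submersion commutes with the boundary $\partial$.
\item Complex subvarieties are cycles.
\item A chain on a locally closed subset has a closure. Given a finite stratification, every chain is uniquely a sum of closures of chains on the strata. We call these its \emph{components}.
\item On a smooth variety, chains supported in a closed set and graded by real codimension compute cohomology with supports in that set.
\end{itemize}

For $a\in\hM$ and $K\ge\max(1,\kappa(a))$, consider the function
\[
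G_a(x)=\Res_{w=0}W\bigl(w^ax(w)\bigr)\,dw\qquad\text{on }L=\hT(\CC[w]/w^K).
\]
Let $C'(a)$ be the complex of chains on $L$, graded by codimension, in the limit $K\to\infty$ under pull-back. Let $C(a)\subset C'(a)$ consist of the chains supported in $\{\re G_a\ge0\}$. Since $G_a$ is homogeneous of degree one in $y$, the cohomology of $C(a)$ is
\[
H^k(a):=H^k\bigl(L,\{G_a=-1\}\bigr).
\]
This is a mixed Hodge structure with weights at least $k-1$, because $L$ and $\{G_a=-1\}$ are smooth. For a graded mixed Hodge structure $H$, put $e(H)=\sum(-1)^kh^{i,j}(H^k)u^{-i}v^{-j}$.

\begin{lemma}\label{lem:sectors}
We have $H^k(a)=0$ for $k<2(\kappa(a)-1)/\delta$. Furthermore
\[
\sum_{\deg a=r}e\bigl(H^*(a)\bigr)=q^{-n-1}\bigl(qV(r)-V(r+1)\bigr).
\]
\end{lemma}

\begin{proof}
Let $a=(m,r)$. Write $F=w^rf(w^mx)=\sum F_iw^i$ and $y=\sum y_iw^i$, so that $G_a=\sum_{i\ge0}y_iF_{-1-i}$. Where $\ord F\le-2$, the equation $G_a=-1$ cuts out an affine hyperplane in the coordinates $y_1,y_2,\dots$, so the relative cohomology of this open set vanishes. Hence $H^*(a)$ is cohomology with supports in a closed subset of $\{\ord F\ge-1\}$. The vanishing follows from Lemma~\ref{lem:codim}.

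Poincar\'e duality gives $e(H^*(a))=q^{-\dim L}\bigl(E(L)-qE(G_a=-1)\bigr)$. Compute this along the fibers of the map that forgets $y$. A fiber contributes $1-q^{-1}$ if $\ord F\ge0$, contributes $-q^{-1}$ if $\ord F=-1$, and contributes $0$ otherwise. The sum over $m$ is therefore $q^{-n}\bigl((1-q^{-1})V(r)-q^{-1}(V(r+1)-V(r))\bigr)$.
\end{proof}

\section{Deforming Toric Fano Varieties}\label{sec:family}

\begin{definition}[cf.~\cite{ACGK}]
A \emph{mutation} of $f$ is a pair $\mu=(m,h)$, with $0\ne m\in M$ and $h\in\CC[N]$ a squarefree non-unit, such that $h^j$ divides $\sum_{\langle m,\nu\rangle=-j}c_\nu x^\nu$ for all $j\ge1$.
\end{definition}

The hypersurface $\{h(x(0))=0\}\subset L$ is a cycle $[\mu]\in C^2(m)$. Indeed $W(w^mx)$ has no pole for $x$ in this hypersurface, so $G_m$ vanishes there. Fix a finite set of mutations of $f$, and let $A=\QQ[[t_\mu]]$ have one variable for each. Let $\fm$ be the maximal ideal of $A$, and $\kk$ its fraction field.

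\subsection{Colliding points}

Let $I$ be a finite set with labels $a_i\in\hM$ and orders $K_i\ge\max(1,\kappa(a_i))$. Consider the smooth variety
\[
J_I=\Bigl\{(z,x):z\in\CC^I,\ x\in\hT\Bigl(\CC[w]\big/\textstyle\prod_i(w-z_i)^{K_i}\Bigr)\Bigr\}.
\]
The sum of the residues at the points $z_i$ of $W\bigl(x\prod_i(w-z_i)^{a_i}\bigr)dw$ is a regular function $G$ on $J_I$. These spaces have two basic properties.
\begin{itemize}
\item[(J1)] Over a diagonal of $\CC^I$, the pair $(J_I,G)$ restricts to the pair obtained by merging the points concerned and adding their labels and orders.
\item[(J2)] Let $I=I'\sqcup I''$. Over the open set where $z(I')\cap z(I'')=\varnothing$ we have $J_I\cong J_{I'}\times J_{I''}$, and $G$ is additive. The map to $J_{I'}$ sends $x$ to $x\prod_{i\in I''}(w-z_i)^{a_i}$.
\end{itemize}
The second is the Chinese Remainder Theorem. Translations of the $w$-line act on $J_I$. For a single point with label $a$ we have $J_I=\CC\times L$, and we identify translation-invariant chains with elements of $C'(a)$.

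Let $\gamma$ be a translation-invariant chain on the space $\Conf_s$ of $s$ distinct points in $\CC$. Take chains $\alpha_i\in C'(a_i)$ for $1\le i\le s$, and mutations $\mu_j=(m_j,h_j)$ for $1\le j\le k$. Let $I$ consist of $s$ \emph{punctures} with labels $a_i$, and $k$ further points with labels $m_j$. By (J2), the part of $J_I$ where all points are distinct is $\Conf_{s+k}\times L^{s+k}$. Let $\Theta$ be the closure in $J_I$ of the chain
\[
(\gamma\times\CC^k)|_{\Conf_{s+k}}\times\alpha_1\times\dots\times\alpha_s\times[\mu_1]\times\dots\times[\mu_k].
\]
Define $\Phi_\gamma(\alpha_1,\dots,\alpha_s;\mu_1,\dots,\mu_k)$ to be the component of $\partial\Theta$ on the small diagonal, where all points coincide. By (J1) it lies in $C'(\sum a_i+\sum m_j)$. It does not depend on the orders $K_i$, and its degree is
\[
\operatorname{codim}\gamma+\textstyle\sum_i|\alpha_i|+3-2s .
\]
If every $\alpha_i$ lies in $C(a_i)$ then $\re G\ge0$ on $\Theta$, so the result lies in $C(\sum a_i+\sum m_j)$. Thus
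\[
\Phi_\gamma(\alpha_1,\dots,\alpha_s)=\sum_{k\ge0}\ \sum_{\mu_1,\dots,\mu_k}\frac{t_{\mu_1}\cdots t_{\mu_k}}{k!}\,\Phi_\gamma(\alpha_1,\dots,\alpha_s;\mu_1,\dots,\mu_k)
\]
is an $A$-multilinear operation on both $\cK=\bigoplus_r\cK_r$ and $\cK'=\bigoplus_r\cK'_r$, where
\[
\cK_r=\Bigl(\bigoplus_{\deg a=r}C(a)\Bigr)[[t]]\ \subset\ \cK'_r=\Bigl(\bigoplus_{\deg a=r}C'(a)\Bigr)[[t]].
\]
Let $D=\Phi_{\Conf_1}$. It has degree one, and $D\equiv\partial$ modulo $\fm$. Write $z<z'$ for $z'-z\in\RR_{>0}$.

\begin{proposition}\label{prop:gerst}
We have $D^2=0$. With the usual signs, the operations $\Phi_{\{z_1<z_2\}}$ and $\Phi_{\Conf_2}$ are the product and bracket of unital Gerstenhaber algebra structures on $H^*(\cK,D)$ and $H^*(\cK',D)$. The same holds after base change to an Artinian $A$-algebra.
\end{proposition}

\begin{proof}
Stratify $J_I$ by the partition of $I$ into blocks of coincident points. We list the components of $\partial\Theta$. On the open stratum we get the terms involving $\partial\gamma$ and $\partial\alpha_i$, and on the small diagonal we get $\Phi_\gamma$.

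Consider any other stratum. We only use $s\le3$. For $s=3$ we only use chains $\gamma$ that, near $z_i=z_j\ne z_l$, are the product of a chain in $z_j-z_i$ and a chain in $(z_i,z_l)$, after possibly exchanging $i$ and $j$. By (J2), the chain $\Theta$ is then a product near our stratum. There is one factor for the positions of the blocks, and for each block there is a chain of the same form as $\Theta$, taken modulo translation.

The boundary acts on one factor at a time. So the component vanishes unless exactly one block has more than one element. It also vanishes if that block contains no puncture, since the corresponding factor is then a complex variety. In the remaining case the component is again of the form $\Theta$, with the block replaced by one puncture that carries the result of applying $\Phi$ to the block.

Now take the component of $\partial\partial\Theta=0$ on the small diagonal, and sum over the mutations. These contribute only factors of even dimension, so they do not affect signs. For $s=1$ we obtain $D^2=0$. For $s=2$ we obtain
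\[
D\Phi_\gamma(\alpha_1,\alpha_2)=\pm\Phi_\gamma(D\alpha_1,\alpha_2)\pm\Phi_\gamma(\alpha_1,D\alpha_2)\pm\Phi_{\partial\gamma}(\alpha_1,\alpha_2).
\]
Thus the product and bracket descend to cohomology. The chain $\{\operatorname{Im}(z_2-z_1)>0\}$ shows that the product is graded commutative, and the symmetry of the bracket is clear. For $s=3$, a cycle $\gamma$ and cocycles $\alpha_i$, we find that the signed sum of the composite operations attached to the three diagonals $z_i=z_j$ is a coboundary. The cycles $\{z_1<z_2<z_3\}$, $\{z_1<z_2\}$ and $\Conf_3$ give associativity, the Leibniz rule and the Jacobi identity.

Finally, a puncture carrying $[L]\in C^0(0)$ imposes no condition. In the product of $[L]$ with $\alpha$, the chain $\Theta$ is therefore pulled back from $\RR_{\ge0}\times\Theta'$, where $\Theta'$ is the chain for $\alpha$ alone. Its boundary has component $\alpha$ on the small diagonal if $k=0$, and none otherwise. So $[L]$ is a unit.
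\end{proof}

\subsection{The family}

Write $\cH^k=H^k(\cK,D)=\bigoplus_r\cH^k_r$ and $R=\cH^0$. For $\mu=(m,h)$ and $a=(m',r)$, let $\varphi_\mu(a)$ be the minimum of $m'$ on the Newton polytope of $h$.

\begin{theorem}\label{thm:family}
The commutative graded $A$-algebra $R$ is free as an $A$-module, with a basis $\theta_a$, $a\in S$, such that
\begin{equation}\label{eq:first}
\theta_a\theta_b\equiv\theta_{a+b}+\sum_{\mu=(m,h)}t_\mu\bigl(\varphi_\mu(a+b)-\varphi_\mu(a)-\varphi_\mu(b)\bigr)\theta_{a+b+m}\pmod{\fm^2}.
\end{equation}
In particular $R$ is a flat deformation of the anticanonical ring of $X_P$.
\end{theorem}

\begin{proof}
The fundamental class $\theta_a=[L]$ lies in $C^0(a)$ exactly when $G_a=0$, that is, when $a\in S$. We have $D\theta_a=0$, because the chains $\Theta$ concerned are complex varieties. Hence the $\theta_a$ form a basis.

For the product, put the punctures at $0$ and $p>0$. The term without mutations is $\theta_{a+b}$. The coefficient of $t_\mu$ counts, for a general polynomial arc $x$, the zeroes $z\ne0,p$ of $h\bigl(x(z)z^a(z-p)^b\bigr)$ that tend to $0$ with $p$. This function has winding number $\varphi_\mu(a+b)$ on a small fixed circle, and has orders $\varphi_\mu(a)$ at $0$ and $\varphi_\mu(b)$ at $p$. The argument principle gives \eqref{eq:first}.
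\end{proof}

\begin{definition}
Let $\hX$ be the complement of the vertex in the cone $\Spec(R\otimes_A\kk)$. The \emph{generic fiber} of the family is the stack $X=[\hX/\mathbb{G}_m]$.
\end{definition}

Thus $X$ is smooth exactly when $\hX$ is smooth. This allows the coarse space $\operatorname{Proj}(R\otimes\kk)$ to have cyclic quotient singularities.

\section{Examples}\label{sec:examples}

We compare \eqref{eq:main} with two computations from~\cite{CCdS}. Nothing later depends on them.

\subsection{Three quadrics}

Let $f=g(x_1)g(x_2)g(x_3)$ with $g(x)=(1+x)^2/x$. Up to an additive constant, which does not affect $V(r)$ for $r\geq 0$, this is the mirror to $V_8$ supported on the cube. We have
\[
\int\tau^{-\ord g}=\frac{2(q-1)\tau}{1-\tau}+(q-2)+\frac{q-1}{q\tau^2-1}
=\Bigl(\frac{q\tau-1}{1-\tau}\Bigr)^2\,\frac{1-\tau^2}{q\tau^2-1},
\]
expanded in the annulus $q^{-1/2}<|\tau|<1$. Therefore
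\[
\sum_r\bigl(qV(r-1)-V(r)\bigr)\tau^r=\Bigl(\frac{q\tau-1}{1-\tau}\Bigr)^7\Bigl(\frac{1-\tau^2}{q\tau^2-1}\Bigr)^3 .
\]
The residue at $\tau=1$ is the Riemann--Roch formula for an intersection of three quadrics in $\PP^6$. At $r=0$ it gives $(q-1)(-1+13q+13q^2-q^3)$, in agreement with $b_2=1$ and $b_3=28$.

\subsection{One polytope with two smoothings}

Let $f_k=z+F_k/z$, where
\[
F_3=\frac{(1+x)(1+y)(1+xy)}{xy},\qquad F_2=\frac{(1+x+xy)(1+y+xy)}{xy}.
\]
These have the same Newton polytope. Each $F_k$ defines a rational elliptic surface, with a fiber of type $I_6$ over $\infty$ and of type $I_k$ over $0$. If $\ord F_k=j\ge0$, then the loops $z$ that count towards $V(r)$ have volume $(q-1)(2r+1+j)$. Only the term proportional to $j$ distinguishes the two surfaces. For $j\geq1$ the locus $\ord F_k=j$ has volume $kj(q-1)^2q^{-j}$. So the volume function for $f_3$ exceeds that for $f_2$ by
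\[
(q-1)^3\sum_{j\ge1}j^2q^{-j}=q+q^2 .
\]
By \eqref{eq:main}, the number $b_2-b_3/2$ should be smaller by one for $f_3$. This is so: the two smoothings are the divisor of bidegree $(1,1)$ in $\PP^2\times\PP^2$, and $\PP^1\times\PP^1\times\PP^1$.

\section{The Mirror Laurent Polynomial Computes the Hirzebruch Genus}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $f$ be a Laurent polynomial in $n$ variables with non-negative real coefficients and Fano Newton polytope. Suppose that, for some finite set of mutations of $f$, the generic fiber $X$ is smooth. Then $X$ is Fano, and for each monomial $u^iv^j$ the coefficients of $u^iv^j$ in
\[
qV(r-1)-V(r)\qquad\text{and}\qquad(q-1)\sum_{p=0}^n(-1)^{n-p}q^p\,\chi\bigl(X,\Omega_X^p(-rK_X)\bigr)
\]
agree for all sufficiently large $r$.
\end{theorem}

We first identify $\cH^k$ with polyvector fields on $\hX$, and then compute Euler characteristics one Hodge type at a time.

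\subsection{Finite generation}

\begin{lemma}\label{lem:fg}
The $R$-module $\cH^k$ is finitely generated, and $\cH^k\otimes\kk$ has rank at most $\binom dk$ over the domain $R\otimes\kk$.
\end{lemma}

\begin{proof}
First work modulo $\fm$, where the cohomology is $\bigoplus_aH^k(a)$. Let $a\in\hM$ and $0\neq b\in S$. Suppose that $\langle b,\nu\rangle=0$ for every exponent $\nu$ of $f$ with $\langle a,\nu\rangle<0$. We claim that multiplication by $\theta_b$ is an isomorphism $H^k(a)\to H^k(a+b)$.

Choose a basis of $\hM$ in which $b$ is a positive multiple of the last vector. Then $G_a=G_{a+b}$, and this function does not involve the last coordinate $x_d$. By the K\"unneth formula, $H^*(a)$ is spanned by chains that either impose no condition on $x_d$, or impose only $x_d(0)\in\RR_{>0}$. A puncture with label $b$ at a point of $\RR_{<0}$ changes only $x_d$, and multiplies $x_d(0)$ by a positive number. So the product of $\theta_b$ with such a chain is the same chain. This proves the claim.

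By Lemma~\ref{lem:sectors}, $H^k(a)=0$ unless $\kappa(a)$ is below a bound depending on $k$. The remaining $a$ fall into finitely many classes, according to the numbers $\min(\langle a,\nu\rangle,0)$. Apply Dickson's lemma to the vectors $(\langle a,\nu\rangle)_\nu$ in one class. It gives finitely many $a$ from which all others in the class are obtained by adding some $b$ as in the claim. Hence $\bigoplus_aH^k(a)$ is finitely generated over $\QQ[S]$. Moreover $\dim H^k(a)$ depends only on the class of $a$, and equals $\binom dk$ for $a\in S$. So
\begin{equation}\label{eq:count}
\dim H^k(\cK_r/\fm)=\tbinom dk\operatorname{rank}_AR_r+O(r^{n-1}).
\end{equation}

By homological perturbation, $\cK_r$ is homotopy equivalent to a complex of finite free $A$-modules with terms $H^k(\cK_r/\fm)\otimes A$. Filter $\cH^k$ by the images of the $H^k(\fm^j\cK)$. On each $\cH^k_r$ this filtration is $\fm$-stable, by Artin--Rees. The associated graded module is a subquotient of $H^k(\cK/\fm)[t]$, so it is finitely generated over $\QQ[S][t]$. Lifts of its generators generate $\cH^k$. The associated graded ring of $R$ is $\QQ[S][t]$, so $R$ is a domain. The bound on the rank follows from \eqref{eq:count}.
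\end{proof}

\subsection{The dual of the volume form}

This is the only step that uses the positivity of $f$. Let $\mathbf e=(0,1)\in\hM$, so that $G_{-\mathbf e}=W(x(0))$. Let $\vartheta$ be a point of the compact torus in $\hT$, and put $\Gamma=\arg^{-1}(\vartheta)\subset\hT$. Take $\vartheta$ so close to $1$ that all monomials of $f$ and of $W$ have argument at most $\pi/3$ in absolute value on $\Gamma$. Then $\Pi=\{x(0)\in\Gamma\}$ is a chain in $C^d(-\mathbf e)$, and $\partial\Pi=0$.

\begin{lemma}\label{lem:Pi}
For almost all such $\vartheta$ we have $D\Pi=0$. For $b_1,\dots,b_d\in S$,
\[
[\theta_{b_1},[\dots,[\theta_{b_d},\Pi]\dots]]\equiv\pm\det(b_1,\dots,b_d)\,\theta_{b_1+\dots+b_d-\mathbf e}\pmod\fm .
\]
\end{lemma}

\begin{proof}
Fix mutations $\mu_1,\dots,\mu_k$ with $k\ge1$, and put the puncture at $0$. Let $Z^\circ$ be the locus where the points are distinct and the conditions $[\mu_j]$ hold. Define $\mathrm{ev}\colon Z^\circ\to\hT$ by $\mathrm{ev}=x(0)\prod_j(-z_j)^{m_j}$. Then $\Theta$ is the closure of $\mathrm{ev}^{-1}(\Gamma)$.

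Work near a point with $z=0$, and represent $x$ by polynomials that do not vanish on a fixed small disc. On $Z^\circ$ the function $f\bigl(x\prod_j(w-z_j)^{m_j}\bigr)$ has no poles in this disc, and it is uniformly bounded on the boundary circle. By the maximum principle $f(\mathrm{ev})$ is bounded. On $\Gamma$ we have $|f|\ge\frac12\sum c_\nu|x^\nu|$, and the right-hand side is a proper function on $T$. The $y$-coordinate of $\mathrm{ev}$ is just $y(0)$. Hence, near our point, $\mathrm{ev}$ maps $\mathrm{ev}^{-1}(\Gamma)$ into a compact subset of $\hT$.

It follows that the part of $\Theta$ over $z=0$ lies in the image of $Z_0\cap\mathrm{ev}^{-1}(\Gamma)$, where $Z_0$ is the part over $z=0$ of the closure of the graph of $\mathrm{ev}$ in $J_I\times\hT$. We have $\dim_\CC Z_0<\dim_\CC Z^\circ$. So for almost all $\vartheta$ this intersection has real dimension at most $2\dim_\CC Z^\circ-2-d$. That is less than $\dim\partial\Theta$, and so $\partial\Theta$ has no component there. Only countably many tuples of mutations occur, so $D\Pi=0$ for almost all $\vartheta$.

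For the second statement, consider a chain $\{\arg x(0)\in c\}$, where $c$ is a cycle in the compact torus. Modulo $\fm$, its bracket with $\theta_b$ is the boundary at $z=0$ of $\{\arg(x(0)(-z)^b)\in c\}$. Up to sign this is a chain of the same form, with $c$ replaced by its Pontryagin product with the circle $b$. Starting from a point, $d$ such steps give $\pm\det(b_1,\dots,b_d)$ times the fundamental cycle.
\end{proof}

\subsection{Polyvector fields}

For $\alpha\in\cH^k$ and $\phi_i\in R$, set $\bar\alpha(\phi_1,\dots,\phi_k)=[\phi_1,[\dots,[\phi_k,\alpha]\dots]]\in R$. Since $\cH^{-1}=0$, the Leibniz and Jacobi identities show that $\bar\alpha$ is an alternating multiderivation, and that it depends $R$-linearly on $\alpha$.

\begin{proposition}\label{prop:poly}
If $\hX$ is smooth, then $\alpha\mapsto\bar\alpha$ induces an isomorphism of sheaves $\cH^k|_{\hX}\cong\bigwedge^kT_{\hX}$ for every $k$. Furthermore $\cO_X(1)\cong\cO_X(-K_X)$.
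\end{proposition}

\begin{proof}
Let $\mathfrak a\subset R$ be the homogeneous ideal generated by the values of $\bar\Pi$. Given a facet of $S$, apply Lemma~\ref{lem:Pi} with $b_1,\dots,b_{d-1}$ independent in that facet and $b_d=\mathbf e$. This shows that $\mathfrak a$ does not vanish on the open torus or on any toric divisor of $\Spec\QQ[S]$. So $R/(\mathfrak a+\fm R)$ has dimension at most $d-2$. By Nakayama's lemma in each degree, the same holds for $(R/\mathfrak a)\otimes\kk$.

On $\hX$, however, $\bar\Pi$ is a section of the line bundle $\bigwedge^dT_{\hX}$. It therefore vanishes nowhere. It has degree $-1$, so $\cO_X(1)\cong\cO_X(-K_X)$. Contracting $\bar\Pi$ with differentials of functions shows that $\cH^k|_{\hX}\to\bigwedge^kT_{\hX}$ is surjective for every $k$.

For $\xi\in\cH^1$, the operator $[\xi,\cdot]$ on $\cH^k$ satisfies the Leibniz rule with respect to the derivation $[\xi,\cdot]$ of $R$. This derivation therefore preserves the Fitting ideals of $\cH^k$. We have just seen that such derivations generate $T_{\hX}$. On a smooth connected variety in characteristic zero, an ideal preserved by all vector fields is zero or the unit ideal. So $\cH^k|_{\hX}$ is locally free. Its rank is at most $\binom dk$ by Lemma~\ref{lem:fg}, and the surjection is an isomorphism.
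\end{proof}

Put $\rho_k(r)=\dim_\kk\cH^k_r\otimes\kk$. Proposition~\ref{prop:poly}, Serre vanishing and the Euler sequence show that for fixed $k$ and $r\gg0$,
\begin{equation}\label{eq:rho}
\rho_k(r)=\chi\bigl(X,\textstyle\bigwedge^kT_X(r)\bigr)+\chi\bigl(X,\bigwedge^{k-1}T_X(r)\bigr),
\end{equation}
and that $\alpha\mapsto\bar\alpha$ is injective on $\cH^k_r\otimes\kk$.

\subsection{Hodge structures}

In general $H^k(\cK_r/\fm)\neq0$ for infinitely many $k$, so we cannot simply take Euler characteristics. We need to know that $D$ respects Hodge types.

Take a list of mutations $\mu_i=(m_i,h_i)$, $1\le i\le\ell$, with repetitions allowed. Make $B=\QQ[\epsilon_1,\dots,\epsilon_\ell]/(\epsilon_i^2)$ into an $A$-algebra by $t_\mu\mapsto\sum_{\mu_i=\mu}\epsilon_i$. For $I\subset\{1,\dots,\ell\}$ write $\epsilon_I=\prod_{i\in I}\epsilon_i$ and $m_I=\sum_{i\in I}m_i$. Then $\cK_r\otimes B$ is the direct sum, over $\deg a=r$, of the complexes
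\[
\cK[a]=\bigoplus_I\epsilon_I\,C(a+m_I),\qquad D=\sum_I\epsilon_I\,\Phi_{\Conf_1}\bigl(\,\cdot\,;(\mu_i)_{i\in I}\bigr).
\]
Define $\cK'[a]$ in the same way.

\begin{proposition}\label{prop:hodge}
The inclusion $\cK[a]\to\cK'[a]$ underlies a morphism in the derived category of mixed Hodge structures. There, $\cK[a]$ is an iterated extension of the complexes $R\Gamma(L,\{G_{a+m_I}=-1\})$, one for each $I$, and $\cK'[a]$ is an iterated extension of copies of $R\Gamma(L)$. In particular $H^k(\cK'[a])$ is of type $(k,k)$.
\end{proposition}

\begin{proof}
We express both complexes through a finite diagram of varieties. Give all points one sufficiently large order. This does not change the cohomology.

\smallskip\noindent\emph{Step 1: the diagram.}
Let $Z_I\subset J_I$ be the closure of $\Conf_{|I|}\times\prod_{i\in I}[\mu_i]$. We have $G=0$ on $Z_I$, and these varieties factorize as in (J2).

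Now add a puncture with label $a$, fixed at $0$. The locus where exactly the points of $I'\subset I$ lie at $0$ is $L\times J^*_{I\setminus I'}$, where the star means that no point is at $0$. Let $U_I$ be the union over $I'$ of the subsets $L\times Z^*_{I\setminus I'}$. This is a closed subvariety, by factorization of the $Z_I$.

For a flag $\sigma=(I_0\subsetneq\dots\subsetneq I_s)$, with $s\geq0$, let $U_\sigma\subset U_{I_s}$ be the open set where
\[
\{0\}\cup z(I_0),\quad z(I_1\setminus I_0),\quad\dots,\quad z(I_s\setminus I_{s-1})
\]
are pairwise disjoint. Let $\tau$ be a subflag of $\sigma$, with largest member $I$. By (J2), $U_\sigma$ is open in $U_\tau\times Z_{I_s\setminus I}$. The projections $g\colon U_\sigma\to U_\tau$ commute and preserve $G$. Chains pull back along $g$, by taking the product with $[Z_{I_s\setminus I}]$ and restricting.

Let $N_\sigma$ be the dimension of the fibers of $J_{\{0\}\sqcup I_s}\to\CC^{\{0\}\sqcup I_s}$. Then $g$ has relative dimension $N_\sigma-N_\tau$. Place a chain of real dimension $j$ on $U_\sigma$ in degree $2N_\sigma-j+s$. Let $\mathrm{Tot}'$ be the sum over $\sigma$ of these chain groups, with differential given by $\partial$ and the alternating sum of pull-backs. Let $\mathrm{Tot}\subset\mathrm{Tot}'$ consist of the chains supported in $\{\re G\ge0\}$.

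\smallskip\noindent\emph{Step 2: comparison.}
Send $\epsilon_{I'}\alpha$ to the element of $\mathrm{Tot}'$ whose only entries are at the flags $(I)$ with $I\supset I'$. The entry at $(I)$ is the chain $\Theta$ for $\alpha$ and $(\mu_i)_{i\in I\setminus I'}$, placed in the part of $U_I$ where the points of $I'$ lie at $0$. These entries are compatible with pull-back, by (J2). By the description of $\partial\Theta$ in the proof of Proposition~\ref{prop:gerst}, we obtain chain maps $\cK'[a]\to\mathrm{Tot}'$ and $\cK[a]\to\mathrm{Tot}$.

Filter the sources by $|I'|$, and the targets by the number of points at $0$. The graded piece of the target indexed by $I'$ is a sum over the flags with $I'\subset I_0$. If $I_0\ne I'$, then the flags $(I_0,\dots,I_s)$ and $(I',I_0,\dots,I_s)$ contribute the same stratum, and the pull-back between them is the identity. These terms cancel in pairs. Only the flag $(I')$ remains, and its stratum is $L$ with the function $G_{a+m_{I'}}$. So both maps are filtered quasi-isomorphisms.

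\smallskip\noindent\emph{Step 3: Hodge modules.}
Let $\mathcal F_\sigma=\omega_{U_\sigma}(-N_\sigma)[-2N_\sigma]$, where $\omega$ is the dualizing complex. The fundamental classes of the $Z_I$ give morphisms $g^*\mathcal F_\tau\to\mathcal F_\sigma$ of complexes of mixed Hodge modules, compatible with composition. Put $c=N_\sigma-N_\tau$. For the underlying sheaves and $i<0$,
\[
\Hom(g^*\mathcal F_\tau,\mathcal F_\sigma[i])=\Hom(g_!\QQ[2c],\QQ[i])=0,
\]
because $g_!\QQ[2c]$ lies in degrees $\le0$. The same vanishing follows for mixed Hodge modules.

By Tubach~\cite{Tub}, the derived categories of mixed Hodge modules and their pull-back functors lift to $\infty$-categories, compatibly with passage to the underlying sheaves. The vanishing above says that the relevant mapping spaces are discrete. So our morphisms lift uniquely to a homotopy coherent diagram, both for Hodge modules and for sheaves. By uniqueness, the diagram of sheaves is the one obtained by resolving each $\omega$ by chains.

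Scaling $y$ identifies $\{\re G<0\}$ with the product of $\{G=-1\}$ and a half-plane. Hence $\mathrm{Tot}\to\mathrm{Tot}'$ underlies
\[
\operatorname*{holim}_\sigma R\Gamma\bigl(U_\sigma,\{G=-1\};\mathcal F_\sigma\bigr)\longrightarrow\operatorname*{holim}_\sigma R\Gamma(U_\sigma;\mathcal F_\sigma).
\]
The filtration in Step~2 is by supports in closed subvarieties. So it is defined at the level of Hodge modules, as is the projection of each graded piece onto the term of the flag $(I')$. Finally $H^k(L)=H^k(\hT)$ is of type $(k,k)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Proposition~\ref{prop:poly} shows that $X$ is Fano. Choose $B$ as above with each mutation repeated $l$ times, and let $l\to\infty$.

The operator $\epsilon_1+\dots+\epsilon_l$ is the raising operator on $(\QQ^2)^{\otimes l}$. Hence $\dim B/t_\mu B=2^{-l}\binom{l}{\lfloor l/2\rfloor}\dim B$, which is $o(\dim B)$. Let $0\neq\phi\in A$ have initial monomial $t^\beta$. Since $B$ is multigraded,
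\[
\dim B/\phi B\le\dim B/t^\beta B=o(\dim B).
\]
It follows that a matrix over $A$ of generic rank $\rho$ has rank $\rho\dim B+o(\dim B)$ over $\QQ$ after tensoring with $B$. For the lower bound, take $\phi$ to be a non-zero $\rho\times\rho$ minor. For the upper bound, apply the lower bound to a matrix whose columns span the generic kernel.

Fix $k$, and take $r\gg0$ as in \eqref{eq:rho}. The finite free model of $\cK_r$ gives
\[
\dim H^k(\cK_r\otimes B)=\rho_k(r)\dim B+o(\dim B).
\]
Now evaluate $\bar\alpha$ on all $k$-tuples from a finite set of generators $\theta_b$ of $R$. This is a generically injective map from $\cH_r^k$ to a finite free $A$-module. After tensoring with $B$ it has rank $\rho_k(r)\dim B+o(\dim B)$.

The brackets are also defined on $\cK'\otimes B$, and $H^0(\cK\otimes B)$ injects into $H^0(\cK'\otimes B)$. So the last map factors through the image of $H^k(\cK_r\otimes B)$ in $H^k(\cK'_r\otimes B)$. By Proposition~\ref{prop:hodge}, that image is a quotient Hodge structure of type $(k,k)$. We conclude that
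\begin{equation}\label{eq:limit}
\lim_{l\to\infty}\frac{h^{i,j}\bigl(H^k(\cK_r\otimes B)\bigr)}{\dim B}=
\begin{cases}\rho_k(r)&\text{if }i=j=k,\\0&\text{otherwise.}\end{cases}
\end{equation}

On the other hand, Proposition~\ref{prop:hodge} and Lemma~\ref{lem:sectors} give, for every $l$,
\[
\frac{e\bigl(H^*(\cK_r\otimes B)\bigr)}{\dim B}=\sum_{\deg a=r}e\bigl(H^*(a)\bigr)=q^{-n-1}\bigl(qV(r)-V(r+1)\bigr).
\]
A given type $(i,j)$ occurs only in degrees $k\le i+j+1$. So for $r\gg0$ we may apply \eqref{eq:limit} and \eqref{eq:rho} in all of these degrees. This gives
\[
q^{-n-1}\bigl(qV(r)-V(r+1)\bigr)\sim\sum_k(-q)^{-k}\rho_k(r)\sim(1-q^{-1})\sum_p(-q)^{-p}\chi\bigl(X,\textstyle\bigwedge^pT_X(r)\bigr).
\]
Since $\bigwedge^pT_X(r)\cong\Omega_X^{n-p}(r+1)$, the theorem follows. \qed

\section{Consequences}\label{sec:consequences}

\subsection{Landau--Ginzburg Hodge numbers}

A \emph{log Calabi--Yau compactification} of $f$ is a smooth projective variety $Z$, birational to $T$, such that:
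\begin{itemize}
\item $f$ extends to a morphism $Z\to\PP^1$, whose fiber $Z_\infty$ is a reduced divisor with simple normal crossings;
\item the invariant volume form on $T$ extends to a nowhere vanishing section of $\omega_Z(Z_\infty)$.
\end{itemize}
Let $Y=Z\setminus Z_\infty$, and let $Y_b$ be a smooth fiber. The Hodge numbers of~\cite{KKP}, in the form given by Harder~\cite{Har}, are $f^{p,j}=\dim\operatorname{Gr}_F^pH^{p+j}(Y,Y_b)$. The mirror conjecture is that $f^{p,j}=h^{n-p,j}(X)$.

\begin{corollary}\label{cor:KKP}
In the situation of Theorem~\ref{thm:main}, every log Calabi--Yau compactification of $f$ satisfies
\[
\sum_j(-1)^jf^{p,j}=\sum_j(-1)^jh^{n-p,j}(X)\qquad\text{for all }p.
\]
If $X'\subset X$ is a smooth anticanonical divisor, then $\chi(X',\Omega^p)=(-1)^{n-1}\chi(Y_b,\Omega^p)$ for all $p$.
\end{corollary}

\begin{proof}
For a set $I$ of components of $Z_\infty$, let $\Sigma_I\subset Z$ be the locus of points that lie on exactly those components. Thus $\Sigma_\varnothing=Y$. By the change of variables formula~\cite{DL}, the arcs centered on $\Sigma_I$ with given contact orders have volume $E(\Sigma_I)(q-1)^{|I|}$. So for $r\ge0$,
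\[
V(r)=\sum_IE(\Sigma_I)(q-1)^{|I|}\binom r{|I|}.
\]
Let $\widetilde V(r)$ be this polynomial in $r$. With $\widetilde V$ in place of $V$, both sides of \eqref{eq:main} are quasi-polynomials, so they agree for all $r\in\ZZ$.

We have $\widetilde V(0)=E(Y)$ and $\widetilde V(0)-\widetilde V(-1)=(q-1)\psi$, where $\psi=\sum_{I\ne\varnothing}E(\Sigma_I)(1-q)^{|I|-1}$. This $\psi$ is the Hodge--Deligne polynomial of the limit mixed Hodge structure at $\infty$, so it agrees with $E(Y_b)$ at $v=1$. At $r=0$, formula \eqref{eq:main} reads
\[
E(Y)-q\psi=\sum_p(-1)^{n-p}q^p\chi(X,\Omega_X^p).
\]
Set $v=1$. By Poincar\'e duality the left-hand side becomes $\sum_{p,j}(-1)^{p+j}f^{p,j}u^{n-p}$. This proves the first statement.

For the second, put $V'(r)=\sum_p(-1)^{n-p}q^p\chi\bigl(X,\Omega_X^p(\log X')(r)\bigr)$. In $K$-theory $\Omega^1_X(\log X')=\Omega^1_X+\cO-\cO(-1)$. Hence $qV'(r-1)-V'(r)$ equals the right-hand side of \eqref{eq:main}. The difference $V'(r)-\widetilde V(r)\in\ZZ[u,v]$ is then divisible by every power of $q$, so it vanishes. The residue sequence now gives
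\[
(q-1)\psi=V'(0)-V'(-1)=(q-1)\sum_p(-1)^{n-1-p}q^p\chi(X',\Omega^p).
\]
Setting $v=1$ completes the proof.
\end{proof}

\subsection{Terminal degenerations}

Suppose that $X_P$ is terminal, so that the only lattice points of $P$ are its vertices and the origin. Let $f=\sum x^\nu$, summed over the vertices. If a Fano manifold $X$ is a $\QQ$-Gorenstein smoothing of $X_P$, then $f$ is the disc potential of a monotone torus in $X$~\cite{GM}. So $f$ is mirror to $X$ in the sense of periods~\cite{Ton}. Examples include all partial flag manifolds~\cite{BCKS}.

\begin{corollary}\label{cor:terminal}
Let $X$ be a Fano manifold, of any dimension, that is a $\QQ$-Gorenstein smoothing of a terminal toric Fano variety $X_P$. Then \eqref{eq:main} and the conclusions of Corollary~\ref{cor:KKP} hold for $X$ and $f=\sum_{\nu\text{ a vertex of }P}x^\nu$.
\end{corollary}

\begin{proof}
We show that the cocycles in \eqref{eq:first} span the first-order graded deformations $\bigoplus_{m\in M}T^1(m)$ of $\CC[S]$.

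The cone $\Spec\CC[S]$ is smooth in codimension two, so Altmann's description~\cite[Corollary~2.7]{Alt} applies. Call $-\langle m,\nu\rangle$ the height of a vertex $\nu$, and slice the cone over $P\times\{1\}$ at height one. The compact faces of the slice correspond to the faces of $P$ of positive height. Then $T^1(m)$ is the space of dilation factors on the compact edges, modulo constants, subject to two conditions: each compact $2$-face closes up, and edges that meet at a vertex of height at least two have equal factors.

Suppose that $\kappa(m)\ge2$. The vertices of height at least two span a connected graph, so all edges through them have the same factor. An edge with both ends at height one lies on a $2$-face whose other vertices are higher. It therefore has that factor too. So $T^1(m)=0$. Clearly $T^1(0)=0$ as well.

Suppose that $\kappa(m)=1$, and let $F$ be the face at height one. We may assume that $F$ is not a point. Its $2$-faces contain no lattice points other than vertices, so they are triangles or parallelograms. The closing conditions then say that the factors are constant on certain classes of edges. If there are $c$ classes, then $\dim T^1(m)=c-1$, and $F=Q_1+\dots+Q_c$ for lattice polytopes $Q_j$, one for each class.

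Every sum of vertices of the $Q_j$ is a lattice point of $F$, and hence a vertex. Each vertex $\nu$ of $F$ is uniquely such a sum, $\nu=\sum\nu_j$. So $\sum_{\nu\in F}x^\nu=h_1\cdots h_c$, where $h_j$ is the sum of the vertex monomials of $Q_j$. The edges of $Q_j$ are primitive, so $h_j$ is squarefree. Thus $\mu_j=(m,h_j)$ is a mutation.

Suppose that $\varphi=\sum\lambda_j\varphi_{\mu_j}$ gives a trivial cocycle, trivialized by $\theta_a\mapsto\eta(a)\theta_{a+m}$. Here $\eta(a)=0$ if $a+m\notin S$, that is, if $\langle a,\nu\rangle=0$ for some vertex $\nu$ of $F$. Then $\varphi-\eta$ is additive on $S$, so it is given by some $(\nu_0,\lambda)\in N_\CC\oplus\CC$. Restricting to the facet $\langle\cdot,\nu\rangle=0$ of $S$ gives $\sum\lambda_j\nu_j=\nu_0-\lambda\nu$ for each vertex $\nu$ of $F$. Comparing the two ends of an edge in the $j$th class gives $\lambda_j=-\lambda$. So the $\mu_j$ span a space of dimension at least $c-1$, which is all of $T^1(m)$.

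Use all of these mutations, and extend scalars to $\CC$. The base is smooth and the Kodaira--Spencer map is surjective, so $R$ is a versal graded deformation. Since $H^1(X_P,-rK_{X_P})=0$ for $r\geq0$, the anticanonical ring of the given smoothing is a graded deformation of $\CC[S]$. After completion it is therefore pulled back from $R$. Smoothness is open on the base, and the numbers $\chi(\Omega^p(-rK))$ are constant on the irreducible locus of smooth fibers. So Theorem~\ref{thm:main} gives \eqref{eq:main} for $X$. The proof of Corollary~\ref{cor:KKP} used only \eqref{eq:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGIS} M.~Abouzaid, S.~Ganatra, H.~Iritani, N.~Sheridan, \emph{The Gamma and Strominger--Yau--Zaslow conjectures: a tropical approach to periods}, Geom. Topol. 24 (2020).

\bibitem{ACGK} M.~Akhtar, T.~Coates, S.~Galkin, A.~Kasprzyk, \emph{Minkowski polynomials and mutations}, SIGMA 8 (2012).

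\bibitem{Alt} K.~Altmann, \emph{One-parameter families containing three-dimensional toric Gorenstein singularities}, in Explicit birational geometry of 3-folds, Cambridge Univ. Press, 2000; arXiv:alg-geom/9609006.

\bibitem{Bat} V.~Batyrev, \emph{Toric degenerations of Fano varieties and constructing mirror manifolds}, in The Fano Conference, Univ. Torino, 2004.

\bibitem{BCKS} V.~Batyrev, I.~Ciocan-Fontanine, B.~Kim, D.~van Straten, \emph{Mirror symmetry and toric degenerations of partial flag manifolds}, Acta Math. 184 (2000).

\bibitem{BD} A.~Beilinson, V.~Drinfeld, \emph{Chiral algebras}, Amer. Math. Soc., 2004.

\bibitem{Bor} L.~Borisov, \emph{Vertex algebras and mirror symmetry}, Comm. Math. Phys. 215 (2001).

\bibitem{Bud} N.~Budur, \emph{Loops and mirrors}, arXiv:2611.14110.

\bibitem{BFLN} N.~Budur, J.~Fern\'andez de Bobadilla, Q.~T.~L\^e, H.~D.~Nguyen, \emph{Cohomology of contact loci}, J. Differential Geom. 120 (2022).

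\bibitem{CS} W.~Casselman, J.~Shalika, \emph{The unramified principal series of $p$-adic groups II: the Whittaker function}, Compositio Math. 41 (1980).

\bibitem{CP} I.~Cheltsov, V.~Przyjalkowski, \emph{Katzarkov--Kontsevich--Pantev conjecture for Fano threefolds}, arXiv:1809.09218.

\bibitem{CCdS} T.~Coates, A.~Corti, G.~da Silva Jr, \emph{On the topology of Fano smoothings}, arXiv:1912.04383.

\bibitem{CKPT} T.~Coates, A.~Kasprzyk, G.~Pitton, K.~Tveiten, \emph{Maximally mutable Laurent polynomials}, Proc. R. Soc. A 477 (2021).

\bibitem{CHP} A.~Corti, P.~Hacking, A.~Petracci, \emph{Smoothing Gorenstein toric Fano 3-folds}, arXiv:2412.06500.

\bibitem{DL} J.~Denef, F.~Loeser, \emph{Germs of arcs on singular algebraic varieties and motivic integration}, Invent. Math. 135 (1999).

\bibitem{Fil} M.~Filip, \emph{Laurent polynomials and deformations of non-isolated Gorenstein toric singularities}, arXiv:2504.04486.

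\bibitem{GM} S.~Galkin, G.~Mikhalkin, \emph{Singular symplectic spaces and holomorphic membranes}, arXiv:2203.10043.

\bibitem{GS} M.~Gross, B.~Siebert, \emph{Intrinsic mirror symmetry}, arXiv:1909.07649.

\bibitem{Har} A.~Harder, \emph{Hodge numbers of Landau--Ginzburg models}, arXiv:1708.01174.

\bibitem{HL} A.~Harder, S.~Lee, \emph{Irregular Hodge numbers of stacky Clarke mirror pairs}, arXiv:2408.09016.

\bibitem{Ilt} N.~Ilten, \emph{Mutations of Laurent polynomials and flat families with toric fibers}, SIGMA 8 (2012).

\bibitem{KS} M.~Kashiwara, P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem{KKP} L.~Katzarkov, M.~Kontsevich, T.~Pantev, \emph{Bogomolov--Tian--Todorov theorems for Landau--Ginzburg models}, J. Differential Geom. 105 (2017).

\bibitem{KY} S.~Keel, T.~Y.~Yu, \emph{The Frobenius structure theorem for affine log Calabi--Yau varieties containing a torus}, Ann. of Math. 198 (2023).

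\bibitem{LP} V.~Lunts, V.~Przyjalkowski, \emph{Landau--Ginzburg Hodge numbers for mirrors of del Pezzo surfaces}, arXiv:1607.08880.

\bibitem{Pom} D.~Pomerleano, \emph{Intrinsic mirror symmetry and categorical crepant resolutions}, arXiv:2103.01200.

\bibitem{Ton} D.~Tonkonog, \emph{String topology with gravitational descendants, and periods of Landau--Ginzburg potentials}, arXiv:1801.06921.

\bibitem{Tub} S.~Tubach, \emph{On the Nori and Hodge realisations of Voevodsky motives}, arXiv:2309.11999.

\end{thebibliography}

\end{document}
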